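\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{geometry}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Almost sure LWP for quasilinear wave equations]{Almost sure well-posedness for quasilinear wave equations with Fourier-Lebesgue data}
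\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quasilinear wave equations on $\T^n$, $n\geq 3$, with random initial data. Following the approach of Gr\"unrock and of Grigoryan and Tanguay to semilinear equations, we measure the data on the Fourier-Lebesgue scale. We prove almost sure local well-posedness for the Gaussian randomization of any data in $\widehat{H}^1_s\times\widehat{H}^1_{s-1}$, $s>\frac{3(n+1)}{4}$, which corresponds to Sobolev regularity $H^{\frac{n+3}{4}+}$. In three dimensions this is the whole subcritical range, and lies half a derivative below the sharp deterministic threshold $H^2$. In higher dimensions it includes supercritical exponents. As an application, we solve the Einstein vacuum equations for random data of regularity $H^{\frac32+}$, whose curvature is not square integrable.
\end{abstract}

\maketitle

\section{Introduction}
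Our subject is the quasilinear wave equation
\begin{equation}\label{main_eq}
 g^{\alpha\beta}(u)\del_\alpha\del_\beta u=q(u)(\del u,\del u)\qquad\text{in }\R\times\T^n,\quad n\geq 3.
\end{equation}
Here $u$ takes values in $\R^m$, $\del u$ is its space-time gradient, and $q(u)$ is an $\R^m$-valued quadratic form. The coefficients are smooth functions of $u$, with $g$ symmetric, $g^{00}=-1$ and $(g^{jk})_{j,k\geq1}$ positive definite. No null condition is imposed. We prescribe
\begin{equation}\label{main_IC}
 u[0]:=(u,\del_tu)|_{t=0}=\ff=(f_0,f_1).
\end{equation}
For semilinear equations it has been known since the work of Bourgain \cite{bourgain} and of Burq and Tzvetkov \cite{BT} that random data can be evolved at regularities where the deterministic theory fails. Our goal is to decide whether this remains true when the metric depends on the solution.

On $\R^{1+n}$ the equation is preserved by $u\mapsto u(\lambda t,\lambda x)$, so the critical exponent for data in $H^\sigma\times H^{\sigma-1}$ is $\sigma_c=\frac n2$. The energy method gives local well-posedness (LWP) for $\sigma>\frac n2+1$. Using Strichartz estimates for rough metrics, Bahouri and Chemin \cite{BC} and Tataru \cite{tataru1} lowered this to $\sigma>\frac{n+1}{2}+\frac14$, and Tataru \cite{tataru3} to $\sigma>\frac{n+1}{2}+\frac16$.

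In dimensions $n=3,4,5$, Smith and Tataru \cite{ST} reached $\sigma>\frac{n+1}{2}$. For $n=3$ this is sharp, by a counterexample of Lindblad \cite{lindblad}. Part of the remaining gap to scaling can be closed for equations with special structure, such as the timelike minimal surface equation \cite{AIT}, \cite{MR}.

For the Einstein vacuum equations in dimension $n=3$, the range $\sigma>2$ is due to Klainerman and Rodnianski \cite{KR}, and it is sharp in wave coordinates \cite{EL}. The bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS} reaches $\sigma=2$ in a different gauge. Rougher solutions, such as the impulsive waves of Luk and Rodnianski \cite{LR}, have been constructed from data with additional regularity in certain directions.

For random data, Bringmann \cite{bringmann} treated the equation $\Box u=|\nabla u|^2$ on $\R^3$ for $\sigma\geq1.984$, by including the low frequencies of the solution in the linear evolution of the high ones. This idea was developed much further in \cite{DNY} and \cite{KLS}. In all of these works the principal part has constant coefficients. We know of no earlier almost sure result for \eqref{main_eq} with a metric depending on $u$ below the deterministic threshold.

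Another way of approaching the critical exponent is to use the Fourier-Lebesgue spaces, which on the torus have the norms
\[
 \|f\|_{\widehat H^r_s}=\|\langle k\rangle^s\widehat f(k)\|_{\ell^{r'}},\qquad \frac1r+\frac1{r'}=1.
\]
The space $\widehat H^1_s$ scales like $H^{s-\frac n2}$. For $\Box u=(\del u)^2$ on $\R^3$, Gr\"unrock \cite{grunrock} proved LWP for $s>\frac2r+1$, $1<r\leq 2$, which approaches the critical value $s=3$ as $r\to1$. Grigoryan and Tanguay \cite{GT} obtained an improvement of the same kind in two dimensions, by reducing the problem to the volume of the intersection of two thickened cones. The gain comes from the fact that, for $r$ near $1$, the Fourier transform of the data cannot concentrate on such a set.

These arguments do not apply directly to \eqref{main_eq}, because waves on a curved background need not stay in $\widehat H^r_s$ when $r\neq2$. However, if $f$ is randomized, then its $\widehat H^1_s$ norm becomes an \emph{operator norm} bound on the covariance. Any flow which is bounded on an $L^2$-based space preserves such a bound.

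We therefore let $\ff$ be a real random Fourier series. We assume that its coefficients $(\widehat f_0(k),\widehat f_1(k))$ are centered Gaussian vectors, independent apart from the relation $\widehat f_j(-k)=\overline{\widehat f_j(k)}$, and that
\begin{equation}\label{FL}
 \sup_k\,\langle k\rangle^{s-j}\big(\E|\widehat f_j(k)|^2\big)^{\frac12}<\infty,\qquad j=0,1.
\end{equation}
For example, one can multiply the Fourier coefficients of any element of $\widehat H^1_s\times\widehat H^1_{s-1}$ by standard Gaussians. Almost surely, $\ff$ belongs to $H^\sigma\times H^{\sigma-1}$ and to $C^\sigma\times C^{\sigma-1}$ for all $\sigma<s-\frac n2$, where $C^\sigma=B^\sigma_{\infty,\infty}$. If the quantities in \eqref{FL} are also bounded below, it almost surely fails to be in $H^\sigma\times H^{\sigma-1}$ for $\sigma=s-\frac n2$. We write $\ff^J=P_{\leq J}\ff$ for the smooth truncation to frequencies $\lesssim J$, with $J$ dyadic.

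We can now state our results.

\begin{theorem}\label{main_thm}
Let $n\geq3$, and suppose that \eqref{FL} holds with $s>\frac{3(n+1)}{4}$. Then, almost surely, there is $T>0$ such that the smooth solutions of \eqref{main_eq} with data $\ff^J$ all exist on $[0,T]$. As $J\to\infty$ they converge in
\[
 C([0,T],H^\sigma)\cap C^1([0,T],H^{\sigma-1})\qquad\text{for every }\sigma<s-\tfrac n2
\]
to a solution $u$ of \eqref{main_eq}--\eqref{main_IC} with $\del u\in L^2_tL^\infty_x$. This solution belongs to the space $Z_T$ of Section \ref{sec2}, and is unique in that space.
\end{theorem}

For the Einstein equations the data must also satisfy the constraints. Fix $\tau\neq0$. Given a nonzero H\"older continuous symmetric tensor $\varsigma$ on the flat torus $(\T^3,e)$ with zero trace and divergence, the conformal method produces the vacuum data
\begin{equation}\label{conf}
 \bar g=\phi^4e,\qquad \bar k=\phi^{-2}\varsigma+\tfrac\tau3\bar g,\qquad -8\Delta\phi+\tfrac23\tau^2\phi^5=|\varsigma|^2\phi^{-7},\quad\phi>0.
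\end{equation}

\begin{theorem}\label{einstein}
Let $\varsigma$ be a nonzero Gaussian series of such tensors, which satisfies the hypotheses on $f_1$ for some $s>3$. Then, almost surely, the data \eqref{conf} have a vacuum development. More precisely, for some $T>0$ there is a continuous Lorentzian metric $\bg\in Z_T$ on $[0,T]\times\T^3$, in wave coordinates, which induces \eqref{conf} and satisfies $\mathrm{Ric}(\bg)=0$ in distributions. It is the uniform limit of the smooth developments associated with $P_{\leq J}\varsigma$, and the first derivatives converge in $L^2_tL^\infty_x\cap L^\infty_tH^{1/2}_x$.
\end{theorem}

\begin{remark}
On the Sobolev scale the range of Theorem \ref{main_thm} is $\sigma>\frac{n+3}{4}$; see Figure 1. For $n=3$ it is the full subcritical range, and matches the endpoint of Gr\"unrock's semilinear theorem. For $n\geq4$ it extends below $\sigma_c$. We do not claim that it is optimal for random data.
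\end{remark}

\begin{remark}
If $\E|\widehat\varsigma(k)|^2\sim\langle k\rangle^{2-2s}$ with $3<s\leq\frac72$, then $\operatorname{curl}\varsigma\notin L^2$ almost surely. By the Codazzi equation, the space-time curvature is then not square integrable on the initial slice. Such data are outside the scope of \cite{KRS}.
\end{remark}

\begin{figure}[h]
\begin{tikzpicture}[x=1.5cm, y=1.3cm]
\fill[gray!40] (3,1.5) -- (7,2.5) -- (7,4) -- (3,2) -- cycle;
\draw[->] (2.4,1) -- (7.5,1) node[below] {$n$};
\draw[->] (2.5,0.9) -- (2.5,4.2) node[left] {$\sigma$};
\draw (3,2) -- (7,4) node[right] {$\sigma=\frac{n+1}{2}$};
\draw[dotted, thick] (3,1.5) -- (7,3.5) node[right] {$\sigma=\frac n2$};
\draw[dashed] (3,1.5) -- (7,2.5) node[right] {$\sigma=\frac{n+3}{4}$};
\foreach \x in {3,4,5,6,7} \draw (\x,1.04) -- (\x,0.96) node[below] {$\x$};
\draw[gray, dashed] (3,1.5) -- (2.5,1.5) node[left, black] {$\frac32$};
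\draw[gray, dashed] (3,2) -- (2.5,2) node[left, black] {$2$};
\end{tikzpicture}
\caption{The exponents below $\frac{n+1}{2}$ covered by Theorem \ref{main_thm} are shaded. The dotted line is the critical exponent.}
\end{figure}

The proof uses no expansion of the solution in the data. To bound $u$ at frequency $N$, we condition on the data at frequencies slightly below $N$. A stability estimate shows that $u$ is a Lipschitz function of the remaining Gaussians, so it is uniformly close to its conditional mean. The mean could still focus. But it solves \eqref{main_eq} with a source given by the covariance of the fluctuations, and the cone intersection bound shows that this source gains a quarter of a derivative. This offsets the quarter of a derivative lost in the Strichartz estimate.

Several ingredients come from elsewhere. The use of sensitivity estimates together with concentration of measure is modeled on stochastic homogenization \cite{GO} and its adaptation to singular SPDE \cite{LOTT}. Lemma \ref{flat} is a wave version of the density estimates of Chen, Hong and Pavlovi\'c \cite{CHP}, and Proposition \ref{bilinear} is analogous to the velocity averaging lemma of DiPerna and Lions \cite{DL}. In relativity the source term is known as high-frequency backreaction; see \cite{HL}.

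In Section \ref{sec2} we define the solution space and reduce Theorem \ref{main_thm} to the tail estimate \eqref{key}. Section \ref{sec3} contains the bilinear estimates for covariances, and Section \ref{sec4} the proof of \eqref{key}. Theorem \ref{einstein} is deduced in Appendix \ref{appA}. The two deterministic propositions of Section \ref{sec2} are proved in Appendix \ref{appB}.


\section{The space $Z_T$, reduction to a tail estimate}\label{sec2}
Set
\[
 \kappa=\frac{n-1}{4}\geq\frac12,\qquad \rho=2\kappa+\frac14=\frac n2-\frac14.
\]
The hypothesis on $s$ allows us to fix $0<\delta<\frac1{100}$ with
\[
 s_0:=\frac n2+1+\kappa+10\delta\leq s.
\]
We then fix $\gamma>0$, sufficiently small in terms of $\delta$ and $n$.

The letters $J,M,N$ denote dyadic numbers $\geq1$. The multiplier $P_{\leq N}$ has symbol $\varphi(k/N)$, where $\varphi$ is smooth, even, equal to $1$ on the unit ball and supported in its double. We put $P_1=P_{\leq1}$ and $P_N=P_{\leq N}-P_{\leq N/2}$, and write
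\[
 w_N=P_Nw,\qquad Dw_N=(\del w_N,Nw_N).
\]
The sharp projection to frequencies of size at least $L$ is $\Pi_L$. Mixed norms $L^pL^q$ are taken over $[0,T]\times\T^n$, with $T\leq1$, and suprema in time are over all $t$.

With $h^{j0}=2g^{0j}$ and $h^{jk}=g^{jk}$, equation \eqref{main_eq} takes the form
\begin{equation}\label{div}
 \sN(u):=\del_t^2u-\del_j\big(h^{j\alpha}(u)\del_\alpha u\big)-Q(u)(\del u,\del u)=0
\end{equation}
for another quadratic form $Q$. Latin indices are spatial. We write $\Box_h=\del_t^2-h^{j\alpha}\del_j\del_\alpha$.

Each dyadic piece of $\del u$ will be the sum of a uniformly small function and a function with very small energy. Accordingly, we define
\begin{align*}
 \|W\|_{Y_N}&=\inf_{W=a+b}\big(N^\kappa\|a\|_{L^\infty L^\infty}+N^\rho\|b\|_{L^\infty L^2}+\|b\|_{L^2L^\infty}\big),\\
 \|W\|_Y&=\sup_NN^\delta\|W_N\|_{Y_N},
\end{align*}
and write $Y_N(T)$, $Y(T)$ when the interval matters. The norms $Y_N$ are translation invariant and increase with $N$, and multiplication by a bounded function is bounded on them. The space $Z_T$ consists of the continuous functions $u$ with $\del u\in C([0,T],L^2)$ and
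\[
 \|u\|_{Z_T}=\|u\|_{L^\infty L^\infty}+\|\del u\|_Y<\infty.
\]
By Bernstein's inequality,
\begin{equation}\label{Y}
 \|W_N\|_{L^2L^\infty}+N^\kappa\|W_N\|_{L^\infty L^2}+N^{-\frac14}\|W_N\|_{L^\infty L^\infty}\lesssim N^{-\delta}\|W\|_Y.
\end{equation}
Summing in $N$, and using Bernstein's inequality once more, we obtain for some $p>4n$
\begin{equation}\label{Y2}
 T^{-\delta}\|W\|_{L^2L^\infty}+\|W\|_{L^\infty L^p}\lesssim\|W\|_Y,\qquad \|u\|_{L^\infty C^{3/4}}\lesssim\|u\|_{Z_T}.
\end{equation}
If $u\in Z_T$ solves \eqref{div}, the equation also gives the crude bound
\begin{equation}\label{crude}
 \|\del^2u_N\|_{L^\infty L^\infty}\lesssim N^n,
\end{equation}
with a constant depending on $\|u\|_{Z_T}$.

We need two deterministic facts. The first is a stability estimate for data in $\sH=H^{\frac12}\times H^{-\frac12}$. Applied on successive short intervals, it gives uniqueness in $Z_T$.

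\begin{prop}\label{stab}
Let $u,u'$ solve \eqref{div} and have norm at most $R$ in $Z_T$, where $T\leq T(R)$. Then $v=u-u'$ satisfies
\[
 N^{-\frac12}\|Dv_N\|_{L^\infty L^2}+N^{-1}\|\Box_{h(u)}v_N\|_{L^\infty L^2}\lesssim_R\|v[0]\|_{\sH}.
\]
\end{prop}

The second propagates frequency envelopes for approximate solutions.

\begin{prop}\label{tame}
Let $w$ be smooth, with $\|w\|_{L^\infty L^\infty}+\|\del w\|_{L^2L^\infty}\leq R$. Let $c_1\geq1$ and $2^{-K}c_N\leq c_{2N}\leq2^{-\gamma}c_N$. Suppose that for each $N$ at least one of the bounds
\[
 \|\del w_N(0)\|_{L^2}+\|P_N\sN(w)\|_{L^1L^2}\leq c_N,\qquad \|\del w_N\|_{L^\infty L^2}\leq c_N
\]
holds. Then, for every $N$ for which the first one holds,
\[
 \|\del w_N\|_{L^\infty L^2}+N^{-\rho-\gamma}\|\del w_N\|_{L^2L^\infty}\lesssim_{R,K}c_N.
\]
\end{prop}

In particular, a smooth solution can be continued as long as its $Z_T$ norm stays bounded, and all of its Sobolev norms are then controlled by those of the data.

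To accommodate the Einstein constraints, we allow a smoother nonlinear correction to the data. Let $\sK$ be a closed bounded subset of $C^{1+\kappa+\delta}\times C^{\kappa+\delta}$. We call a map $\sR$ on $\sK$ \emph{admissible} if
\begin{itemize}
 \item its image is bounded in $H^{\frac n2+1}\times H^{\frac n2}$;
 \item it is Lipschitz from the norm of $\sH$ to the norm of $\sH$;
 \item it maps the trigonometric polynomials in $\sK$ of any given degree to a bounded subset of $C^\infty$.
\end{itemize}
When $\ff^J\in\sK$, let $u^J$ be the maximal smooth solution with data $\ff^J+\sR(\ff^J)$.

\begin{theorem}\label{general}
Assume \eqref{FL} with $s>\frac{3(n+1)}{4}$, let $\sR$ be admissible, and fix $J_0$. For almost every sample such that $\ff^J\in\sK$ for all $J\geq J_0$, there is $T>0$ for which the solutions $u^J$, $J\geq J_0$, are bounded in $Z_T$. They converge uniformly to a solution $u\in Z_T$, and $\del u^J\to\del u$ in $L^2L^\infty\cap L^\infty H^\kappa$.
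\end{theorem}

Theorem \ref{main_thm} follows by taking $\sR=0$, $J_0=1$, and for $\sK$ the balls of integer radius. Indeed, Proposition \ref{tame} with $c_N=CN^{1-\sigma}$ then bounds the sequence, and hence gives its convergence, in all the stated Sobolev spaces.

Put $y^J_N(T)=N^\delta\|\del u^J_N\|_{Y_N(T)}$. Since $\sK$ and the image of $\sR$ are bounded, there is $R_0\geq1$ such that $y_N^J(0)\leq R_0$ whenever $\ff^J\in\sK$. Define the event
\[
 \sG^J_T=\big\{\ff^J\in\sK,\ u^J\text{ exists on }[0,T],\ \|\del u^J\|_{Y(T)}\leq R_0+2\big\}.
\]
On this event $\|u^J\|_{Z_T}\leq R$ for a fixed $R$. From now on, constants may depend on $\sK$, $\sR$ and the bound in \eqref{FL}, but not on $J$ or $T$. Our main estimate is
\begin{equation}\label{key}
 \PP\big(\sG^J_T\cap\{y^J_N(T)>CN^{-\delta}\}\big)\leq Ce^{-N^\gamma},\qquad 0<T\leq T(R).
\end{equation}

\begin{proof}[Proof of Theorem \ref{general}, assuming \eqref{key}]
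We first compare different times and truncations. For $T'\leq T$ and $J'\leq J$, we have on $\sG^J_T\cap\sG^{J'}_T$
\begin{equation}\label{compare}
 y^J_N(T)\leq y^{J'}_N(T)+CN^n/J',\qquad y_N^J(T)\leq y_N^J(T')+CN^{2n}(T-T')^{\frac12}.
\end{equation}
The first bound follows from Proposition \ref{stab} and Bernstein's inequality, because $\|\ff^J-\ff^{J'}\|_\sH\lesssim1/J'$. For the second, take a nearly optimal splitting $a+b$ on $[0,T']$, set $b(t)=b(T')$ for $t>T'$, and use \eqref{Y} and \eqref{crude}.

Let $N_0\geq J_0$ be large. Discard the events in \eqref{key} for all $N>N_0$, all $J\leq N^{2n}$, and all positive multiples $T\leq T(R)$ of $N^{-6n}$. Their total probability tends to zero as $N_0\to\infty$. Consider a remaining sample, and suppose that it lies in $\sG^J_T$ for all $J_0\leq J\leq J_1$, where $T\leq T_0$. We claim that
\begin{equation}\label{improve}
 y_N^J(T)\leq R_0+1\qquad\text{for all }N\text{ and }J_0\leq J\leq J_1,
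\end{equation}
provided $T_0=T_0(N_0)$ is small. For $N\leq N_0$, use \eqref{compare} with $T'=0$. For $N>N_0$, replace $J$ by $\min(J,N^{2n})$, and then $T$ by the largest multiple of $N^{-6n}$ not exceeding it. By \eqref{compare} this costs $O(N^{-n})$. The resulting quantity is at most $\max(R_0,CN^{-\delta})$, which proves the claim.

For a smooth solution, $\|\del u^J\|_{Y(T)}$ is continuous in $T$. So \eqref{improve} and the continuation criterion show that every remaining sample with $\ff^J\in\sK$ for all $J\geq J_0$ lies in $\sG^J_{T_0}$ for $J_0\leq J\leq J_1$. Here $J_1$ is arbitrary. By Proposition \ref{stab} each $Du^J_N$ converges uniformly as $J\to\infty$, and \eqref{Y} controls the sum over $N$. This gives the stated convergence, which suffices to pass to the limit in \eqref{div}. Finally, let $N_0\to\infty$.
\end{proof}


\section{Bilinear estimates for covariances}\label{sec3}
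In this section $\E$ is the expectation on an arbitrary probability space. For a random element $V$ of $L^2(\T^n)$ or $L^2(\R^n)$, put
\[
 \|V\|_\op=\sup_{\|\psi\|_{L^2}=1}\big(\E|\langle V,\psi\rangle|^2\big)^{\frac12},\qquad \|V\|_\HS=\big(\E\|V\|_{L^2}^2\big)^{\frac12}.
\]
A deterministic bounded operator on $L^2$ is bounded for both norms. If the Fourier coefficients of $V$ are orthogonal random variables, then $\|V\|_\op$ is the supremum of their $L^2(\PP)$ norms. It is our substitute for the $\widehat H^1_0$ norm. Duality in $x$ for each fixed $x'$ gives
\begin{equation}\label{kernel}
 \big\|\E[V(x)V'(x')]\big\|_{L^2_{x,x'}}\leq\|V\|_\op\|V'\|_\HS.
\end{equation}
On the torus, counting frequencies gives
\begin{equation}\label{rank}
 \|P_{\leq M}V\|_\HS\lesssim M^{\frac n2}\|V\|_\op.
\end{equation}

All coefficients $h$ below are bounded, with $(h^{jk})$ symmetric and uniformly positive definite. We begin with constant $h$. The characteristic roots of $\Box_h$ are then $\tau_\pm(\xi)=\omega\cdot\xi\pm|A\xi|$, with $\omega$, $A$ and $A^{-1}$ bounded. Let $U_\pm(t)$ be the multiplier $e^{it\tau_\pm(\xi)}$.

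\begin{lemma}\label{flat}
Let $V,V'$ be random elements of $L^2(\R^n)$ with Fourier supports in $|\xi|\sim N$ and $|\xi|\sim M$ respectively, where $M\leq N$. For either choice of each sign,
\[
 \big\|\Pi_L\E[U_{\pm_1}(t)V\cdot U_{\pm_2}(t)V']\big\|_{L^2(\R^{1+n})}\lesssim\frac{M^{\frac n2}}{\min(L,M)^{\frac12}}\|V\|_\op\|V'\|_\HS.
\]
\end{lemma}

\begin{proof}
Up to a constant, the space-time Fourier transform of the expectation is
\[
 \int\E\big[\widehat V(\xi-\eta)\widehat{V'}(\eta)\big]\,\delta_0\big(\tau-\tau_{\pm_1}(\xi-\eta)-\tau_{\pm_2}(\eta)\big)\,d\eta,
\]
where $\delta_0$ is the Dirac mass. As in \cite[Lemma 3.1]{GT}, the Cauchy-Schwarz inequality in $\eta$, followed here by \eqref{kernel}, reduces the claim to a bound for the measure of the intersection of two cones:
\[
 \int_{|\eta|\sim M,\ |\xi-\eta|\sim N}\delta_0\big(\tau-\tau_{\pm_1}(\xi-\eta)-\tau_{\pm_2}(\eta)\big)\,d\eta\lesssim\frac{M^n}{\min(L,M)},\qquad|\xi|\geq L.
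\]
A linear change of variables reduces this to $\tau_\pm=\pm|\xi|$. Let $r=|\eta|$, $r'=|\xi-\eta|$, and let $d\leq r$ be the distance from $\eta$ to the line $\R\xi$. After integration over rotations about this line, $d\eta$ becomes $c_nd^{n-3}rr'|\xi|^{-1}dr\,dr'$. Since $n\geq3$, the integral is $O(M^{n-1}N/|\xi|)$. If $M\ll N$ we have $|\xi|\sim N$, and otherwise we use $|\xi|\gtrsim L$.
\end{proof}

To pass to variable coefficients, we freeze them at the scale $N^{-\frac12}$. Let $h$ be deterministic, and suppose that $B(t)=\|\del h(t)\|_{L^\infty}$ has integral $O(1)$. Split $[0,T]$ into $O(N^{\frac12})$ intervals $I$, with left endpoints $t_I$, such that
\begin{equation}\label{intervals}
 \int_I(1+B)\,dt\leq N^{-\frac12}.
\end{equation}
Fix a real Schwartz function $\chi\neq0$ with Fourier support in $|\xi|\leq\frac1{10}$. Put $\chi_y(x)=\chi(N^{\frac12}(x-y))$, and let $L^2_y$ refer to the measure $N^{\frac n2}dy$ on $[0,2\pi]^n$. We regard functions on $\T^n$ as periodic functions on $\R^n$. Then
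\begin{equation}\label{windows}
 \|\chi_yF\|_{L^2_yL^2(\R^n)}=\|\chi\|_{L^2}\|F\|_{L^2(\T^n)},\qquad \|\Pi_LF\|_{L^2(\T^n)}\lesssim\|\Pi_{L/2}(\chi_y^2F)\|_{L^2_yL^2(\R^n)},
\end{equation}
the latter for $L\geq N^{\frac12}$. The identity is Fubini's theorem, and holds with any $L^2$ function in place of $\chi$. For the inequality, expand $F$ in a Fourier series and apply Parseval's identity in $y$.

Let $\Box_{I,y}$ be the operator with constant coefficients $h(t_I,y)$. On $I$ we have
\[
 |h(t,x)-h(t_I,y)|\lesssim B(t)|x-y|+N^{-\frac12}.
\]
Hence, for $N^{\frac12}<M\leq N$, the function $\chi_yz_M$ has frequency $\sim M$, and
\begin{equation}\label{freeze}
 \Box_{I,y}(\chi_yz_M)=\chi_y\Box_hz_M+N^{\frac12}(1+B(t))\,\Psi_y\cdot\big(Dz_M,M^{-1}\nabla\del z_M\big),
\end{equation}
with deterministic coefficients satisfying $|\Psi_y(t,x)|\lesssim\langle N^{\frac12}(x-y)\rangle^{-2n}$. Note also that each component of $\chi_yDz_M$ is a bounded linear combination of the functions $\del(\tilde\chi_yz_M)$ and $M\tilde\chi_yz_M$, where $\tilde\chi$ is $\chi$ or one of its first derivatives. Formula \eqref{freeze} applies to these windows as well.

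\begin{prop}\label{bilinear}
Suppose that $\|h\|_{L^\infty C^{3/4}}+\|\del h\|_{L^1L^\infty}\lesssim1$. Let $M\leq N$, and let $z$ be a smooth random function such that
\[
 \|Dz_{M'}(t)\|_\op+N^{-\frac12}\|\Box_hz_{M'}(t)\|_\op\leq1\qquad\text{for }M'\in\{M,N\},\ t\in[0,T].
\]
Then
\[
 \big\|\Pi_L\E[Dz_N\otimes Dz_M]\big\|_{L^2L^2}\lesssim\frac{M^nN^{\frac14}}{\min(L,M)^{\frac12}}.
\]
\end{prop}

\begin{proof}
\noindent$\bullet$\quad\textbf{The case} $\min(L,M)\leq N^{\frac12}$. At a fixed time, each Fourier coefficient of the expectation is a sum of $O(M^n)$ coefficients of the kernel in \eqref{kernel}. By the Cauchy-Schwarz inequality, \eqref{kernel} and \eqref{rank}, its $L^2$ norm is $O(M^n)$, which suffices.

\noindent$\bullet$\quad\textbf{The case} $\min(L,M)>N^{\frac12}$. We first note that
\begin{equation}\label{HSbound}
 \|Dz_M(t)\|_\HS+N^{-\frac12}\|\Box_hz_M(t)\|_\HS\lesssim M^{\frac n2}.
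\end{equation}
This follows from \eqref{rank}, except for the part of $\Box_hz_M$ at frequencies $\gg M$. That part involves only the frequencies $\gg M$ of $h$, so its $\HS$ norm is $O(M^{\frac14}\|Dz_M\|_\HS)$.

By Duhamel's formula for \eqref{freeze}, each component of $\chi_yDz_N$ can be written on $I$ as
\[
 \sum_\pm\Big(U_\pm(t)V_\pm+\int_{t_I}^tU_\pm(t)H_\pm(t')\,dt'\Big),
\]
where $U_\pm$ are the propagators of $\Box_{I,y}$. The components of $\chi_yDz_M$ have the same form, with $V'_\pm$ and $H'_\pm$. The hypothesis, together with \eqref{intervals}--\eqref{HSbound}, gives
\begin{align*}
 \sup_y\Big(\|V_\pm\|_\op+\int_I\|H_\pm\|_\op\,dt'\Big)&\lesssim1,\\
 \Big\|\,\|V'_\pm\|_\HS+\int_I\|H'_\pm\|_\HS\,dt'\Big\|_{L^2_y}&\lesssim M^{\frac n2}.
\end{align*}
We multiply the two representations, apply Minkowski's inequality to the two time integrals, and use Lemma \ref{flat}. By the inequality in \eqref{windows},
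\[
 \big\|\Pi_L\E[Dz_N\otimes Dz_M]\big\|_{L^2(I\times\T^n)}\lesssim M^n\min(L,M)^{-\frac12}.
\]
Summing the squares over the $O(N^{\frac12})$ intervals finishes the proof.
\end{proof}


\section{The proof of estimate \eqref{key}}\label{sec4}
Fix $J$ and $T\leq T(R)$, and write $u=u^J$, $\sG=\sG^J_T$. Each Fourier coefficient of $\ff^J$ is a linear function of its own standard Gaussian vector. We collect these into one standard Gaussian vector $\zeta$ of finite dimension. By continuous dependence for smooth solutions, $\sG$ is a Borel set on which $u$ is a Borel function of $\zeta$. By Proposition \ref{tame}, the solutions with $\zeta\in\sG$ form a bounded subset of $C^\infty$, with bounds that depend on $J$.

For dyadic $N$, put
\[
 N_-=N^{1-\gamma},\qquad N_+=N^{1+2\gamma}.
\]
We write $X\lessapprox X'$ for $X\lesssim N^{C\gamma}X'$, where $C$ depends only on $n$. Split $\zeta=(\zeta',\zeta'')$, where $\zeta'$ generates the frequencies $|k|\leq N_-$. An \emph{$N$-section} is a set
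\[
 \Sigma=\{\zeta'':(\zeta',\zeta'')\in\sG\}.
\]
We call it \emph{thick} if its Gaussian measure is at least $e^{-N^\gamma}$, and \emph{thin} otherwise. The normalized Gaussian measure on a section is denoted by $\PP_N$, and the corresponding average by $\E_N$.

Fubini's theorem gives three facts. The thin $N$-sections have total probability at most $e^{-N^\gamma}$. On a thick $N$-section, $\E_N\E_M=\E_N$ for $M\geq N$. Finally, on a thick $N$-section,
\begin{equation}\label{thin}
 \PP_N(\text{the }M\text{-section is thin})\leq e^{N^\gamma-M^\gamma}\lesssim M^{-10n},\qquad M\geq2N.
\end{equation}

The Fourier-Lebesgue hypothesis enters as follows. By \eqref{FL}, the map $\zeta''\mapsto\ff^J\in\sH$ has Lipschitz constant $O(N_-^{\frac12-s_0})$. As $\sR$ is admissible, two solutions $u,\tilde u$ on the same $N$-section satisfy
\begin{equation}\label{lip}
 \|u[0]-\tilde u[0]\|_\sH\lessapprox N^{\frac12-s_0}|\zeta''-\tilde\zeta''|.
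\end{equation}

\begin{lemma}\label{conc}
Let $F$ be a bounded real Borel function on a thick $N$-section $\Sigma$, with Lipschitz constant $\ell$ on a Borel subset $\Sigma'$. Then
\[
 \E_N|F-\E_NF|^2\lesssim N^\gamma\ell^2+\PP_N(\Sigma\setminus\Sigma')\sup|F|^2.
\]
If $\Sigma'=\Sigma$, then $\PP_N(|F-\E_NF|>CN^\gamma\ell)\lesssim e^{-N^{2\gamma}}$. Moreover, $|\E_N\zeta''|\lesssim N^\gamma$.
\end{lemma}

\begin{proof}
Extend $F|_{\Sigma'}$ to the whole space with the same Lipschitz constant and supremum, and let $c$ be the Gaussian mean of the extension. By the Gaussian concentration inequality \cite{ledoux}, the extension differs from $c$ by more than $\ell r$ with probability at most $2e^{-r^2/2}$. Therefore
\[
 \PP_N\big(\Sigma'\cap\{|F-c|>\ell r\}\big)\leq\min\big(1,2e^{N^\gamma-r^2/2}\big).
\]
Integration in $r$ bounds $\E_N|F-c|^2$, and hence the variance. If $\Sigma'=\Sigma$, it also gives $|\E_NF-c|\lesssim N^{\gamma/2}\ell$, and the tail bound follows. For the last claim, apply the same argument to a linear functional of norm one, which needs no extension and has $c=0$.
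\end{proof}

In the next three lemmas $\Sigma$ is a thick $N$-section, and
\[
 \bar u=\E_Nu,\qquad z=u-\bar u.
\]
By convexity, $\bar u$ and $z$ are bounded in $Z_T$ and satisfy \eqref{crude}.

\begin{lemma}\label{fluct}
There is $\Sigma'\subset\Sigma$, with $\PP_N(\Sigma\setminus\Sigma')\lesssim e^{-N^\gamma}$, on which
\begin{gather}
 \|Dz_M\|_{L^\infty L^\infty}\lesssim N^{-\kappa-9\delta}(M/N)^2\qquad\text{for }M\leq N,\label{fl1}\\
 \sum_M\big(\|\del z_M\|_{Y_N}+N\|z_M\|_{Y_N}\big)\lesssim N^{-\delta},\qquad\|z\|_{L^\infty L^\infty}\lesssim N^{-\frac34}.\label{fl2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{lip}, Proposition \ref{stab} and Bernstein's inequality, $Du_M(t,x)$ is a Lipschitz function on $\Sigma$, with constant
\[
 \lessapprox M^{\frac{n+1}{2}}N^{\frac12-s_0}\leq(M/N)^2N^{-\kappa-10\delta}.
\]
Apply the tail bound of Lemma \ref{conc} for all $M\leq N$ and all $(t,x)$ in a grid of spacing $N^{-10n}$. The number of these events is polynomial in $N$, and \eqref{crude} extends the bound from the grid to all points. This proves \eqref{fl1}. For \eqref{fl2}, use \eqref{fl1} when $M\leq N$. When $M>N$, use the bound on $\|z\|_{Z_T}$ and \eqref{Y}.
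\end{proof}

\begin{lemma}\label{cov}
For $M'\leq M\leq N_+$ and $0<L\leq N$,
\[
 \big\|\Pi_L\E_N[Dz_M\otimes Dz_{M'}]\big\|_{L^2L^2}\lesssim N^{-\rho-19\delta}\Big(\frac NL\Big)^{\frac12}\Big(\frac{M'}{N}\Big)^2.
\]
\end{lemma}

\begin{proof}
We apply Proposition \ref{bilinear} on $(\Sigma,\PP_N)$, with $h=h(\bar u)$. Let $v=u-\tilde u$ be the difference of two solutions on $\Sigma'$. By Proposition \ref{stab} and \eqref{fl2},
\[
 \|\Box_{h(\bar u)}v_M(t)\|_{L^2}\lesssim\big(M+N^{-\frac34}M^{\frac32}\big)\|v[0]\|_\sH\lesssim M\|v[0]\|_\sH.
\]
Also, $\|Dv_M(t)\|_{L^2}\lesssim M^{\frac12}\|v[0]\|_\sH$. Now pair $Du_M(t)$ and $\Box_{h(\bar u)}u_M(t)$ with a unit vector of $L^2$, and use \eqref{lip} and the variance bound of Lemma \ref{conc}. The term coming from $\Sigma\setminus\Sigma'$ is negligible by \eqref{crude}. We obtain
\[
 \|Dz_M(t)\|_\op+M^{-\frac12}\|\Box_{h(\bar u)}z_M(t)\|_\op\lessapprox N^{1-s_0}=N^{-\frac n2-\kappa-10\delta},
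\]
and the same with $M'$ in place of $M$. Proposition \ref{bilinear} therefore gives the bound
\[
 \lessapprox\frac{(M')^nN^{\frac14}}{\min(L,M')^{\frac12}}N^{-n-2\kappa-20\delta}\lessapprox N^{-\rho-20\delta}\Big(\frac NL\Big)^{\frac12}\Big(\frac{M'}{N}\Big)^{n-\frac12}.
\]
Since $n-\frac12\geq2$ and $M'\leq N_+$, the lemma follows.
\end{proof}

We can now estimate the conditional mean.

\begin{lemma}\label{mean}
We have
\[
 \|\del\bar u_N\|_{L^\infty L^2}+N^{-\rho-\gamma}\|\del\bar u_N\|_{L^2L^\infty}\lesssim N^{-\rho-4\delta}.
\]
\end{lemma}

\begin{proof}
Let $\sM$ be the supremum of $M^{\rho+4\delta}\|\del\E_Mu_M\|_{L^\infty L^2}$ over all $M$ and all thick $M$-sections. It is finite, because the solutions are bounded in $C^\infty$. We will show that
\begin{equation}\label{selfimp}
 \|\del\bar u_N\|_{L^\infty L^2}+N^{-\rho-\gamma}\|\del\bar u_N\|_{L^2L^\infty}\lesssim N^{-\rho-4\delta}\big(1+N^{-\gamma}\sM\big).
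\end{equation}
Using this for large $N$, and \eqref{Y} for the remaining $N$, we get $\sM\leq C+\frac12\sM$. Thus $\sM\lesssim1$, and \eqref{selfimp} gives the lemma.

In proving \eqref{selfimp} we may assume that $N$ is large. Put
\[
 \Theta=N^{-\rho-5\delta}+(1+\sM)N_+^{-\rho-4\delta}.
\]
By the definition of $\sM$ and \eqref{thin},
\begin{equation}\label{higher}
 \E_N\|D\E_Mu_M\|_{L^\infty L^2}\lesssim(1+\sM)M^{-\rho-4\delta}\qquad\text{for }M>N_+.
\end{equation}
Whenever we use Lemma \ref{fluct} below, the quantity being averaged is $O(N_+)$ on all of $\Sigma$, by \eqref{Y}. The set $\Sigma\setminus\Sigma'$ therefore contributes $O(N_+e^{-N^\gamma})$, and we ignore it.

\noindent$\bullet$\quad\textbf{The covariances.} Let
\[
 \sC_0=N_+\E_N[z\otimes\del z],\qquad\sC_1=\E_N[\del z\otimes\del z],\qquad L=N_-/4.
\]
We claim that
\begin{equation}\label{Cbounds}
 \|\sC_i\|_{L^2L^2}\lesssim N^{-2\kappa},\qquad\|\Pi_L\sC_i\|_{L^2L^2}\lesssim\Theta,\qquad i=0,1.
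\end{equation}
Since $\rho>2\kappa$, the definition of $Y_N$ gives
\begin{equation}\label{product}
 \|WW'\|_{L^2L^2}\lesssim N^{-2\kappa}\|W\|_{Y_N}\|W'\|_{Y_N}.
\end{equation}
With \eqref{fl2}, this proves the first bound.

For the second, expand $\sC_i$ as a sum over pairs $M'\leq M$ of components of $\E_N[Dz_M\otimes Dz_{M'}]$. The coefficients are $O(1+N_+/M')$. By Lemma \ref{cov}, the terms with $M\leq N_+$ contribute $O(N^{-\rho-18\delta})$.

For $M>N_+$ we condition again. With $\tilde z=u-\E_Mu$, we have
\[
 \E_N[Dz_M\otimes Dz_{M'}]=\E_N\E_M[D\tilde z_M\otimes D\tilde z_{M'}]+\E_N[D\E_Mu_M\otimes Dz_{M'}].
\]
In the first term we apply Lemma \ref{cov} on each thick $M$-section, and use \eqref{thin} for the thin ones. The total contribution is at most a constant times
\[
 \sum_{M>N_+}\sum_{M'\leq M}\frac{M}{M'}\Big[M^{-\rho-19\delta}\Big(\frac ML\Big)^{\frac12}\Big(\frac{M'}{M}\Big)^2+M^{-10n}\Big]\lesssim N^{-\rho-18\delta}.
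\]
For the second term, \eqref{fl1} and \eqref{Y} give
\[
 \sum_{M'}(1+N_+/M')\|Dz_{M'}\|_{L^2L^\infty}\lesssim1\qquad\text{on }\Sigma',
\]
so its total contribution is $O(\Theta)$ by \eqref{higher}. This proves \eqref{Cbounds}.

\noindent$\bullet$\quad\textbf{The equation for the mean.} We expand the identity $\E_N\sN(\bar u+z)=0$ in $z$. The linear terms have mean zero, so that, suppressing contractions,
\[
 \sN(\bar u)=\del_j\big(N_+^{-1}h'(\bar u)\,\sC_0+\E_Nr_0\big)+Q(\bar u)\,\sC_1+\E_Nr_1.
\]
With $B=\|\del u\|_{L^\infty_x}+\|\del\bar u\|_{L^\infty_x}$, which is bounded in $L^2_t$, the remainders satisfy
\[
 |r_0|\lesssim B|z|^2,\qquad|r_1|\lesssim B|z||\del z|+B^2|z|^2.
\]
On $\Sigma'$, \eqref{fl2} and \eqref{product} bound $N|z|^2$ and $|z||\del z|$ in $L^2L^2$ by $N^{-1-2\kappa}$. Moreover, if $Nz=a+b$ is a splitting provided by \eqref{fl2}, then $|z|^2\lesssim N^{-2}|a|^2+N^{-1}|b|$, because $z$ is bounded. Thus $|z|^2$ is $O(N^{-1-2\kappa})$ in $L^\infty L^2$. Altogether,
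\[
 N_+\|\E_Nr_0\|_{L^1L^2}+\|\E_Nr_1\|_{L^1L^2}\lessapprox N^{-1-2\kappa}=N^{-\rho-\frac34}.
\]
For a smooth function $F$ and $M\geq N_-$, we also have
\[
 \|P_M(F(\bar u)\sC_i)\|_{L^1L^2}\lesssim\|\Pi_L\sC_i\|_{L^2L^2}+M^{-1}\|\nabla\bar u\|_{L^2L^\infty}\|\sC_i\|_{L^2L^2}.
\]
Indeed, $(1-\Pi_L)\sC_i$ contributes only when multiplied by frequencies $\gtrsim M$ of $F(\bar u)$. Hence \eqref{Cbounds} yields
\begin{equation}\label{source}
 \|P_M\sN(\bar u)\|_{L^1L^2}\lesssim\begin{cases}1,&M<N_-,\\ \Theta,&N_-\leq M\leq N_+.\end{cases}
\end{equation}

\noindent$\bullet$\quad\textbf{The envelope.} The data satisfy $\|\del\bar u_M(0)\|_{L^2}\lesssim1$ for all $M$. For $M>2N_-$, the function $P_M\ff^J$ is linear in $\zeta''$ and does not depend on $\zeta'$. So the last claim of Lemma \ref{conc}, \eqref{FL} and the bound on $\sR$ give
\begin{equation}\label{data}
 \|\del\bar u_M(0)\|_{L^2}\lesssim N^\gamma M^{1-s_0}+M^{-\frac n2}\lesssim\Theta,\qquad M>2N_-.
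\end{equation}
We apply Proposition \ref{tame} to $\bar u$, with
\[
 c_M=CM^{-\gamma}\Big(N(1+M/N_-)^{-10n/\gamma}+N_+^\gamma\Theta\Big).
\]
For $M\leq N_+$ its first alternative holds, by \eqref{source} and \eqref{data}. For $M>N_+$ the second one holds, by \eqref{higher} and the identity $\bar u_M=\E_N\E_Mu_M$. Finally, since $\rho>1$,
\[
 c_N\lesssim N^{1-10n}+N^{2\gamma^2}\Theta\lesssim N^{-\rho-4\delta}\big(1+N^{-\gamma}\sM\big).
\]
This is \eqref{selfimp}.
\end{proof}

\begin{proof}[Proof of estimate \eqref{key}]
On the subset $\Sigma'$ of a thick $N$-section, split $\del u_N=\del z_N+\del\bar u_N$. By \eqref{fl1} and Lemma \ref{mean},
\[
 \|\del u_N\|_{Y_N}\lesssim N^{-9\delta}+N^{\gamma-4\delta}\lesssim N^{-2\delta}.
\]
The thin sections and the sets $\Sigma\setminus\Sigma'$ have total probability $O(e^{-N^\gamma})$.
\end{proof}


\appendix

\section{The Einstein vacuum equations}\label{appA}
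We deduce Theorem \ref{einstein} from Theorem \ref{general}, with $n=3$ and $\kappa=\frac12$. Fix $\Lambda\geq1$, and consider the symmetric tensors with zero trace and divergence such that
\begin{equation}\label{TT}
 \|\varsigma\|_{C^{1/2+\delta}}\leq\Lambda,\qquad\|\varsigma\|_{L^2}\geq\Lambda^{-1}.
\end{equation}
Almost surely, there are integers $\Lambda$ and $J_0$ such that $P_{\leq J}\varsigma$ satisfies \eqref{TT} for all $J\geq J_0$.

The equation for $\phi$ in \eqref{conf} is solved by sub- and supersolutions, as in \cite{isenberg}. A large constant is a supersolution. If $(1-8\Delta)w=|\varsigma|^2$, then $w\sim_\Lambda1$, because the Green function is integrable and has a positive lower bound. For small $c=c(\Lambda,\tau)$, the function $cw$ is a subsolution. So there is a solution $\phi\sim_\Lambda1$, which is unique by the maximum principle. By Schauder estimates it is bounded in $C^{\frac52+\delta}\subset H^{\frac52}$, and it is bounded in $C^\infty$ when $\varsigma$ is.

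For two tensors satisfying \eqref{TT},
\[
 (-8\Delta+V)(\phi-\phi')=(\phi')^{-7}(\varsigma+\varsigma')\cdot(\varsigma-\varsigma'),\qquad V\sim_\Lambda1.
\]
Multiplication by a $C^{\frac12+\delta}$ function is bounded on $H^{-\frac12}$. Hence
\begin{equation}\label{philip}
 \|\phi-\phi'\|_{H^1}\lesssim\|\varsigma-\varsigma'\|_{H^{-1/2}}.
\end{equation}

We take zero initial shift and initial lapse $\phi^2$, which makes the rough part of the data linear in $\varsigma$. Thus, at $t=0$,
\begin{gather*}
 \bg=\phi^4(-dt^2+e),\qquad\del_t\bg_{jk}=-2\phi^2\bar k_{jk}=-2\varsigma_{jk}-\tfrac23\tau\phi^6e_{jk},\\
 \del_t\bg_{00}=2\tau\phi^6,\qquad\del_t\bg_{0j}=-\del_j\phi^4.
\end{gather*}
The second line is the wave coordinate condition $\bg^{\alpha\beta}(2\del_\alpha\bg_{\beta\mu}-\del_\mu\bg_{\alpha\beta})=0$. These data have the form $\ff+\sR(\ff)$, where $\ff=(0,-2\varsigma)$ and $\sR$ collects the terms containing $\phi$. The bounds on $\phi$ and \eqref{philip} show that $\sR$ is admissible on the set $\sK$ defined by \eqref{TT}.

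After division by $-\bg^{00}$, the reduced Einstein equations have the form \eqref{main_eq} near the compact set of possible initial values of $\bg$. Outside a neighborhood of this set, we interpolate the coefficients to those of the flat wave equation. Theorem \ref{general} now gives smooth solutions $\bg^J$, $J\geq J_0$, which are bounded in $Z_T$ and converge. Since $\|\bg^J(t)-\bg^J(0)\|_{L^\infty}\lesssim t^{\frac12}$ uniformly in $J$, they solve the unmodified equations after $T$ is decreased.

The data of $\bg^J$ satisfy the constraints and the wave coordinate condition. By the theorem of Choquet-Bruhat \cite{CB}, a smooth solution of the reduced equations with such data satisfies that condition throughout and is Ricci flat. The convergence in Theorem \ref{general} is strong enough to pass to the limit in both statements. This proves Theorem \ref{einstein}.


\section{The deterministic estimates}\label{appB}
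We use the Strichartz estimates for constant $h$ \cite{KT} in the following form. If $w$ has frequency $\sim N$ and $\Box_hw=H+H'$ on $I\times\R^n$, where $|I|\leq1$ and $n\geq3$, then
\begin{equation}\label{St}
 \|\del w\|_{L^2L^\infty}\lesssim N^{2\kappa+\gamma}\big(\|\del w(t_I)\|_{L^2}+\|H\|_{L^1L^2}+N^{2\kappa+\gamma}\|H'\|_{L^2L^1}\big).
\end{equation}
This follows, by H\"older's and Bernstein's inequalities, from the estimates for an admissible pair whose time exponent is slightly larger than $2$. The next lemma is a version of the estimate of \cite{BC}, \cite{tataru1}.

\begin{lemma}\label{linear}
If $\|\del h\|_{L^1L^\infty}\lesssim1$ and $\Box_hv_N=F+F'$, then
\[
 \|\del v_N\|_{L^\infty L^2}+N^{-\rho-\gamma}\|\del v_N\|_{L^2L^\infty}\lesssim\|\del v_N(0)\|_{L^2}+\|F\|_{L^1L^2}+N^{\rho+\gamma}\|F'\|_{L^2L^1}.
\]
\end{lemma}

\begin{proof}
Call the two terms on the left $E$ and $S$, and the right hand side $\Gamma$. Multiplying the equation by $\del_tv_N$ and using Gronwall's inequality gives $E^2\lesssim\Gamma(\Gamma+E+S)$. So it suffices to show that $S\lesssim E+\Gamma$, and we may assume $N\geq2$.

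Apply \eqref{St} to \eqref{freeze} with $M=N$, and take the norm in $L^2_y$. Besides \eqref{intervals} and \eqref{windows}, we use the inequalities
\[
 \|G\|_{L^\infty}\lesssim\|\chi_yG\|_{L^2_yL^\infty(\R^n)},\qquad\|\chi_yG\|_{L^2_yL^1(\R^n)}\lesssim\|G\|_{L^1(\T^n)}.
\]
The first follows by evaluating at a fixed $x$, and the second from Minkowski's inequality. The result is
\[
 \|\del v_N\|_{L^2(I,L^\infty)}\lesssim N^{2\kappa+\gamma}(E+\Gamma).
\]
Summing the squares over $I$ costs a factor $N^{\frac14}$.
\end{proof}

We also need two standard Littlewood-Paley estimates. If $|h|_\theta$ is the H\"older seminorm of order $0<\theta\leq1$, then
\begin{equation}\label{comm}
 \|[P_N\del_j,h]V_M\|_{L^2}\lesssim N\max(N,M)^{-\theta}|h|_\theta\|V_M\|_{L^2}.
\end{equation}
For $M\lesssim N$ this is the usual kernel bound, while for $M\gg N$ only the frequencies $\sim M$ of $h$ contribute. Next, if $F$ is smooth, $w$ is bounded and $N\geq2$, then for every $K$
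\begin{equation}\label{moser}
 \|P_NF(w)\|\lesssim\sum_M\min\big(1,(M/N)^K\big)\|w_M\|,
\end{equation}
where the norm is that of $L^2$ or of $Y_N$. Indeed, telescoping gives $F(w)=F(0)+\sum_Mm^{(M)}w_M$, with $\|\nabla^km^{(M)}\|_{L^\infty}\lesssim_kM^k$. For $M\ll N$ only the frequencies $\sim N$ of $m^{(M)}$ contribute.

\begin{proof}[Proof of Proposition \ref{stab}]
Subtracting the equations, we get, with $h=h(u)$,
\begin{equation}\label{diff}
 \Box_hv_N=[P_N\del_j,h^{j\alpha}]\del_\alpha v+P_N\nabla(W^1v)+P_N(W^2\del v)+P_N(W^3v).
\end{equation}
Here $|W^3|\lesssim|\del u'|^2$, while $W^1$ and $W^2$ are sums of terms $GW$, with $G$ a smooth function of $(u,u')$ and $W\in\{\del u,\del u'\}$. By \eqref{moser}, $\|G_N\|_{Y_N}\lesssim N^{-1-\delta}$. Hence, by \eqref{Y},
\[
 \|P_N(GW)\|_{Y_N}\lesssim\sum_{M\gtrsim N}\|W_M\|_{Y_N}+\|G_{\sim N}\|_{Y_N}\|W_{\ll N}\|_{L^\infty L^\infty}\lesssim N^{-\delta}.
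\]
So $W^1$ and $W^2$ are bounded in $Y$. We write $a+b$ for the splittings of their dyadic pieces, and set
\[
 X=\sup_NN^{-\frac12}\big(\|Dv_N\|_{L^\infty L^2}+N^{-\rho-\gamma}\|Dv_N\|_{L^2L^\infty}\big),
\]
which is finite by \eqref{Y}.

\noindent$\bullet$\quad\textbf{The bound on $Dv_N$.} We claim that each term of \eqref{diff} contributes $O(T^\delta N^{\frac12}X)$ to the right hand side in Lemma \ref{linear}. For the commutator this follows from \eqref{comm} with $\theta=1$, and \eqref{Y2}. For the last term, $\|W^3\|_{L^1L^\infty}\lesssim T^\delta$.

In the second term, the frequencies $\gtrsim N$ of $v$ are handled by placing $W^1$ in $L^1L^\infty$. For the others, we pair $a$ with $\|v\|_{L^\infty L^2}$ and $b$ with $\|v_{\ll N}\|_{L^2L^\infty}$, to get
\[
 N\|W^1_{\sim N}v_{\ll N}\|_{L^1L^2}\lesssim T^{\frac12}N\big(N^{-\kappa-\delta}+N^{-\rho-\delta}N^{\rho+\gamma-\frac12}\big)X\lesssim T^{\frac12}N^{\frac12}X.
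\]

In the third term, the frequencies $\lesssim N$ of $\del v$ are handled by placing $W^2$ in $L^1L^\infty$. What remains is $\sum_{M\gg N}P_N(W^2_{\sim M}\del v_M)$. The splitting of $W^2$ writes this as $F+F'$, where
\begin{equation}\label{HH}
 \|F\|_{L^\infty L^2}\lesssim\sum_{M\gg N}M^{\frac12-\kappa-\delta}X\lesssim X,\qquad\|F'\|_{L^\infty L^1}\lesssim N^{\frac12-\rho-\delta}X.
\end{equation}
This proves the claim. Note that $\kappa\geq\frac12$ was used in both of the last two displays.

We recover $v_1$ from $\del_tv_1$ by integration in time. Lemma \ref{linear} then gives $X\lesssim\|v[0]\|_\sH+T^\delta X$, and so $X\lesssim\|v[0]\|_\sH$ for $T\leq T(R)$.

\noindent$\bullet$\quad\textbf{The bound on $\Box_hv_N$.} We now estimate \eqref{diff} in $L^\infty L^2$. The commutator is $O(N^{\frac34}X)$, by \eqref{comm} with $\theta=\frac34$. So is the third term: we use \eqref{Y} for the frequencies $\lesssim N$ of $\del v$, and \eqref{HH} with Bernstein's inequality for the rest. Finally, $\|v\|_{L^\infty L^r}\lesssim X$ for all $r<\frac{2n}{n-1}$. By \eqref{Y2}, $W^1$ and $W^3$ are bounded in $L^\infty L^{p/2}$, where $\frac p2>2n$. Hence $W^1v$ and $W^3v$ are $O(X)$ in $L^\infty L^2$, and the total is $O(NX)$.
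\end{proof}

\begin{proof}[Proof of Proposition \ref{tame}]
Let $\|f\|_c=\sup_N\|f_N\|_{L^2}/c_N$, and put
\[
 E(t)=1+\|\del w(t)\|_c,\qquad B(t)=\|\del w(t)\|_{L^\infty}.
\]
The function $E$ is bounded, since $w$ is smooth. As $\sum_{M\gtrsim N}c_M\lesssim c_N$, we have the product rule
\[
 \|ff'\|_c\lesssim\|f\|_{L^\infty}\|f'\|_c+\|f\|_c\|f'\|_{L^\infty}.
\]
By \eqref{moser}, $N\|P_NF(w)\|_{L^2}\lesssim Ec_N$ for smooth $F$. With $h=h(w)$,
\[
 \Box_hw_N=P_N\sN(w)+[P_N\del_j,h^{j\alpha}]\del_\alpha w+P_N\big(Q(w)(\del w,\del w)\big).
\]
The last term is $O((B+B^2)Ec_N)$ in $L^2$. In the commutator we use \eqref{comm}, with $\theta=1$, for the frequencies $\gtrsim N$ of $\del w$. The remaining part is $P_N\del_j(h_{\sim N}\del w_{\ll N})$. Both parts are $O(BEc_N)$ in $L^2$.

We apply Lemma \ref{linear} on $[0,t]$ for those $N$ which satisfy the first alternative, and use the second alternative for the others. This gives
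\[
 E(t)\lesssim1+\int_0^t(B+B^2)E\,dt'.
\]
By Gronwall's inequality $E\lesssim1$, and one more application of Lemma \ref{linear} gives the $L^2L^\infty$ bound.
\end{proof}


\begin{thebibliography}{99}

\bibitem{AIT} A. Ai, M. Ifrim and D. Tataru, \emph{The time-like minimal surface equation in Minkowski space: low regularity solutions}, Invent. Math. \textbf{235} (2024).

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. \textbf{121} (1999).

\bibitem{bourgain} J. Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{176} (1996).

\bibitem{bringmann} B. Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021).

\bibitem{BT} N. Burq and N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent. Math. \textbf{173} (2008).

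\bibitem{CHP} T. Chen, Y. Hong and N. Pavlovi\'c, \emph{Global well-posedness of the NLS system for infinitely many fermions}, Arch. Ration. Mech. Anal. \textbf{224} (2017).

\bibitem{DNY} Y. Deng, A. Nahmod and H. Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. \textbf{228} (2022).

\bibitem{DL} R. DiPerna and P.-L. Lions, \emph{Global weak solutions of Vlasov-Maxwell systems}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem{EL} B. Ettinger and H. Lindblad, \emph{A sharp counterexample to local existence of low regularity solutions to Einstein equations in wave coordinates}, Ann. of Math. \textbf{185} (2017).

\bibitem{CB} Y. Four\`es-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. \textbf{88} (1952).

\bibitem{GO} A. Gloria and F. Otto, \emph{An optimal variance estimate in stochastic homogenization of discrete elliptic equations}, Ann. Probab. \textbf{39} (2011).

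\bibitem{GT} V. Grigoryan and A. Tanguay, \emph{Improved well-posedness for the quadratic derivative nonlinear wave equation in 2D}, arXiv preprint, August 2013.

\bibitem{grunrock} A. Gr\"unrock, \emph{On the wave equation with quadratic nonlinearities in three space dimensions}, J. Hyperbolic Differ. Equ. \textbf{8} (2011).

\bibitem{HL} C. Huneau and J. Luk, \emph{High-frequency solutions to the Einstein equations}, Classical Quantum Gravity \textbf{41} (2024).

\bibitem{isenberg} J. Isenberg, \emph{Constant mean curvature solutions of the Einstein constraint equations on closed manifolds}, Classical Quantum Gravity \textbf{12} (1995).

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).

\bibitem{KR} S. Klainerman and I. Rodnianski, \emph{Rough solutions of the Einstein-vacuum equations}, Ann. of Math. \textbf{161} (2005).

\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. \textbf{202} (2015).

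\bibitem{KLS} J. Krieger, J. L\"uhrmann and G. Staffilani, \emph{Probabilistic small data global well-posedness of the energy-critical Maxwell-Klein-Gordon equation}, Arch. Ration. Mech. Anal. \textbf{247} (2023).

\bibitem{ledoux} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.

\bibitem{LOTT} P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis, \emph{A diagram-free approach to the stochastic estimates in regularity structures}, Invent. Math. \textbf{237} (2024).

\bibitem{lindblad} H. Lindblad, \emph{Counterexamples to local existence for quasilinear wave equations}, Math. Res. Lett. \textbf{5} (1998).

\bibitem{LR} J. Luk and I. Rodnianski, \emph{Local propagation of impulsive gravitational waves}, Comm. Pure Appl. Math. \textbf{68} (2015).

\bibitem{MR} G. Moschidis and I. Rodnianski, \emph{On well-posedness for the timelike minimal surface equation}, arXiv preprint, 2022.

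\bibitem{ST} H. Smith and D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. \textbf{162} (2005).

\bibitem{tataru1} D. Tataru, \emph{Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation}, Amer. J. Math. \textbf{122} (2000).

\bibitem{tataru3} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. \textbf{15} (2002).

\end{thebibliography}

\end{document}
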